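# The sharp Weinstock inequality for arbitrary domains in ℝⁿ

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we determine the supremum of the first Steklov eigenvalue over all bounded Lipschitz domains in $\mathbb R^n$ with given boundary area. This answers a question of Girouard–Polterovich and Fraser–Schoen. The supremum is not attained, and maximizing sequences subconverge to a ball whose concentric core carries additional boundary area. We also find the sharp relation between the first eigenvalue, the perimeter and the volume, solve the weighted Neumann problem in the remaining dimensions $3\le n\le6$, and find the exact growth rate in $k$ of the maximal $k$-th Steklov eigenvalue.

## 1. Introduction

A *domain* is a bounded connected open set $\Omega\subset\mathbb R^n$ with Lipschitz boundary. We write $S_\Omega$ for surface measure on $\partial\Omega$, $B$ for the unit ball, and $\omega=|\partial B|$. For a nonzero finite measure $\nu$ on $\overline\Omega$ without atoms, let $0=\lambda_0\le\lambda_1(\Omega,\nu)\le\cdots$ be the min-max values of
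$$\int_\Omega|\nabla v|^2\,dx\Big/\int v^2\,d\nu$$
over Lipschitz functions. The Steklov eigenvalues are $\sigma_k(\Omega)=\lambda_k(\Omega,S_\Omega)$.

Bisterzo, Ognibene, Roychowdhury and Siclari [BORS] recently quantified how $\lambda_k(\Omega,\nu)$ varies with $\nu$. Their motivation was the use of varying measures in [GKL] to solve the Steklov isoperimetric problem in the plane. We solve that problem for $\sigma_1$ in all higher dimensions.

### 1.1. Previous results

- Weinstock [Ws] proved $\sigma_1|\partial\Omega|\le2\pi$ for simply connected planar domains. For arbitrary planar domains the sharp constant is $8\pi$, by Girouard, Karpukhin and Lagacé [GKL].
- Brock [Br] proved that the ball maximizes $\sigma_1$ at fixed volume.
- At fixed boundary area, the ball is maximal among convex domains [BFNT] and among smooth outward-minimizing domains [GWZ].
- For $n\ge3$, Fraser and Schoen [FS] showed that the ball is not maximal at fixed boundary area, even among contractible domains. They gave a non-sharp upper bound and left the sharp value open; see also [GP, Open Problem 2].
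- Vinokurov [V] proved that $\lambda_1(\Omega,\nu)\,\nu(\overline\Omega)\le\frac{n-1}{n-2}\,\omega$ when $|\Omega|=|B|$. This is sharp exactly when $n\ge7$. He asked whether the ball is the optimal domain when $3\le n\le6$.

Together, [Br] and [V] give $\sigma_1^{n-1}|\partial\Omega|\le\frac{n-1}{n-2}\,\omega$. To my knowledge this was the best general bound. As noted in [V], the sharp constant was not known in any dimension $n\geq 3$.

### 1.2. The extremal profiles

From now on $n\ge3$ and $r=|x|$. For each $\kappa\in[0,1)$ we define a radius $a\in(0,1]$, a number $\Psi_n(\kappa)$, and two functions $f,h$ on $(0,1]$.

**Dimensions $n\ge7$.** Put
$$a=\left(\frac{(n-1)(1-\kappa)}{n-1+\kappa}\right)^{1/n},\qquad \Psi_n(\kappa)=\frac{n-1}{n-2}\,a^{n-2}.$$
Let $h=0$. Let $f=1$ on $(0,a]$ and $f=\frac1n\big((n-1)\frac ra+(\frac ar)^{n-1}\big)$ on $[a,1]$.

**Dimensions $3\le n\le6$.** Let $\Theta$ be the smooth odd solution of
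$$\Theta''+\frac{n-1}{r}\Theta'=\frac{n-1}{r^2}\sin\Theta\cos\Theta,\qquad\Theta(0)=0,\quad\Theta'(0)=1.$$
It is the profile of the smooth rotationally symmetric harmonic map $(\sin\Theta\,\frac xr,\cos\Theta)$ from $\mathbb R^n$ to $\mathbb S^n$ studied by Jäger and Kaul [JK]. Let $T$ be the first positive zero of $\Theta'$. Let $t_0$ be the zero in $(0,T)$ of
$$N(t)=(n-2)\cos\Theta(t)-t\Theta'(t)\sin\Theta(t).$$

For $t\in(t_0,T]$, let $F,H$ be the $C^1$ functions that equal $\sin\Theta,\cos\Theta$ on $[0,t]$ and have the form
$$F=A_1r+A_2r^{1-n},\qquad H=A_3+A_4r^{2-n}\qquad\text{for }r\ge t.$$
Let $R\ge t$ be the point where $F'H=FH'$. Put $f(r)=F(Rr)$, $h(r)=H(Rr)$, and
$$\kappa=\frac{RF'(R)}{F(R)},\qquad a=\frac tR,\qquad \Psi_n(\kappa)=\frac{(n-1)\sin^2\Theta(t)-t^2\Theta'(t)^2}{n-2}\,a^{n-2}.$$
We prove below that $T,t_0,R$ are well defined and that $t\mapsto\kappa$ is a homeomorphism of $(t_0,T]$ onto $[0,1)$.

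**In all dimensions**, set $\Psi_n(1)=0$, which makes $\Psi_n$ continuous on $[0,1]$. For $\kappa<1$ put
$$u(x)=\Big(f(r)\frac xr,\ h(r)\Big),\qquad V_\kappa=|\nabla u|^2\,\mathbf 1_{\{r<a\}},\qquad \nu_\kappa=\kappa S_B+V_\kappa\,dx .$$

### 1.3. New results

**Theorem A.** *Let $n\ge3$ and*
$$W_n=\max_{0\le\kappa\le1}\ \kappa^{n-2}\big(\kappa+\Psi_n(\kappa)\big).$$
*Every domain $\Omega\subset\mathbb R^n$ satisfies*
$$\sigma_1(\Omega)^{n-1}\,|\partial\Omega|<W_n\,\omega .$$
*The constant is optimal, even among smooth domains with connected boundary.*

*Let $\Omega_j$ be a maximizing sequence with $|\Omega_j|=|B|$. After translating and passing to a subsequence,*
$$|\Omega_j\triangle B|\to0\qquad\text{and}\qquad S_{\Omega_j}\rightharpoonup S_B+\kappa^{-1}V_\kappa\,dx,$$
*where $\kappa\in(0,1)$ realizes the maximum defining $W_n$.*

For orientation, numerical evaluation gives $W_3\approx1.41$, with $\kappa\approx0.89$ and $a\approx0.43$. The ball gives $1$ and the previous upper bound was $2$. These approximations are not used in the proofs.

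The next theorem describes all constraints between $\sigma_1$, perimeter and volume.

**Theorem B.** *The closure in $(0,\infty)^2$ of the set $\{(\sigma_1(\Omega),|\partial\Omega|/\omega):|\Omega|=|B|\}$ is*
$$\{(\kappa,P):\ 0<\kappa\le1,\ \ 1\le P\le1+\Psi_n(\kappa)/\kappa\}.$$

Both theorems rest on a sharp inequality for measures that dominate a multiple of surface measure.

**Theorem C.** *Let $0\le\kappa<1$ and $|\Omega|=|B|$. If $\nu\ge\kappa S_\Omega$ and $\lambda_1(\Omega,\nu)\ge1$, then*
$$\nu(\overline\Omega)\le\omega\big(\kappa+\Psi_n(\kappa)\big).$$
*Equality holds if and only if $(\Omega,\nu)=(B,\nu_\kappa)$ up to translation.*

The case $\kappa=0$, $n\ge7$ is due to Vinokurov [V]. The case $\kappa=0$, $n\le6$ answers his question for Lipschitz domains.

**Corollary D.** *Let $3\le n\le6$ and $|\Omega|=|B|$. Then*
$$\lambda_1(\Omega,\nu)\,\nu(\overline\Omega)\le\frac{n-1}{n-2}\,\omega\,\sin^2\Theta(T).$$
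*Up to translation, equality holds exactly when $\Omega=B$ and $\nu$ is a multiple of $V_0\,dx$. The same constant is the supremum of $\sigma_1(\Omega)|\partial\Omega|$ over these domains.*

For higher eigenvalues, Colbois, El Soufi and Girouard [CEG] proved $\sigma_k|\partial\Omega|^{1/(n-1)}\le C_nk^{2/n}$. Weyl's law suggests the exponent $1/(n-1)$. The true exponent lies strictly between the two.

**Theorem E.** *For $n\ge3$ and $k\ge1$, with implied constants depending only on $n$,*
$$\sup_\Omega\sigma_k(\Omega)|\Omega|^{\frac1n}\asymp k^{\frac1{n-1}},\qquad \sup_\Omega\sigma_k(\Omega)|\partial\Omega|^{\frac1{n-1}}\asymp k^{\frac{n^2-2}{n(n-1)^2}}.$$

In $\mathbb R^3$ the last exponent is $7/12$.

### 1.4. Method

Small holes can add any continuous interior density to the boundary measure, but they cannot remove the outer boundary. The relaxed problem therefore has the constraint $\nu\ge\kappa S_\Omega$. This leads to an obstacle problem for maps with $|u|\ge1$. The map $u$ above is a harmonic map into the sphere on the *core* $r\le a$, and a harmonic function on the *shell* $a<r<1$. The main work is to embed $u$ in a family of trial maps that is large enough for centering and whose every member satisfies the sharp bound (Lemmas 4 and 5).

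We use several known ideas:

- centering and mass transplantation, from Weinberger [Wb];
- conformal centering, from Hersch [He];
- conversion of a boundary integral into a volume integral, as in Freitas–Laugesen [FL];
- decrease of energy under conformal maps of the target, as in El Soufi [E];
- the map $x/|x|$ together with Hardy's inequality for $n\ge7$, from [V];
- homogenization by small holes, from [GHL, GL, GKL].

## 2. The model maps

Put $m=n-1\ge2$. A dot denotes $r\,\frac{d}{dr}$.

**Lemma 1.** *Let $3\le n\le6$.*

1. *$T$ exists and $\cos\Theta(T)<0$. The function $q=\dot\Theta/\sin\Theta$ satisfies $0<q<1$ and $\dot q<0$ on $(0,T)$.*
2. *$N$ has a unique zero $t_0$ in $(0,T)$, and $N<0$ on $(t_0,T]$.*
3. *For $t\in(t_0,T]$ we have $A_1,A_2>0$, $A_3<0$ and $A_4\ge0$. The point $R$ exists, is unique, and depends continuously on $t$. Moreover $H(R)<0$, and $F'H-FH'>0$ on $(0,R)$.*
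4. *We have $\kappa\in[0,1)$. At $t=T$ we have $\kappa=0$ and $a=1$. As $t\downarrow t_0$ we have $R\to\infty$, $1-\kappa\asymp R^{-n}$ and $\Psi_n\asymp R^{2-n}$.*

*Proof.* (1) The equation reads $\ddot\Theta+(m-1)\dot\Theta=m\sin\Theta\cos\Theta$. The energy $\dot\Theta^2-m\sin^2\Theta$ strictly decreases from its limit $0$ at $r=0$. Hence $0<\Theta<\pi$, and $(\Theta,\dot\Theta)$ tends to the equilibrium $(\pi/2,0)$ as $r\to\infty$. This equilibrium is a focus because $(m-1)^2<4m$. So $T$ exists. At $T$ we have $\ddot\Theta\le0$ and the solution is not at equilibrium, so $\cos\Theta(T)<0$.

The equation gives
$$q=1-\tfrac{m-1}{2(m+3)}r^2+O(r^4),\qquad \dot q=-(m-1)q+(m-q^2)\cos\Theta .$$
Thus $\dot q<0$ near $0$. At a first zero of $\dot q$ in $(0,T)$ we would have $0<q<1$ and $\ddot q=-(m-q^2)q\sin^2\Theta<0$, which is impossible.

(2) We have $N(0)=m-1$ and $\dot N=-(\dot\Theta^2+m\sin^2\Theta)\cos\Theta$. So $N$ strictly decreases while $\cos\Theta>0$. On the rest of $(0,T]$ it is negative by its definition.

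(3) The matching conditions at $r=t$ are
$$nA_1t=\sin\Theta\,(m+q\cos\Theta),\qquad nA_2t^{-m}=\sin\Theta\,(1-q\cos\Theta),$$
$$(m-1)A_3=N(t),\qquad (m-1)A_4t^{1-m}=q\sin^2\Theta .$$
They give the stated signs.

Let $J=r^m(F'H-FH')$. Then $J=r^m\Theta'$ on $(0,t]$, and $J'=mr^{m-2}FH$. On $[t,\infty)$ the function $H$ is nonincreasing with limit $A_3<0$. So $J$ increases while $H>0$ and then strictly decreases to $-\infty$. If $t<T$, then $J(t)>0$. If $t=T$, then $J(t)=0$ and $H(t)<0$. In both cases $J$ has exactly one zero $R\ge t$, and $H(R)<0$. This zero is simple, hence continuous in $t$.

(4) We have $\kappa=RH'(R)/H(R)\ge0$ and $1-\kappa=nA_2R^{-m}/F(R)>0$. At $t=T$ we have $R=T$ and $H'(R)=0$. As $t\downarrow t_0$, $A_3\to0$ while $A_1,A_2,A_4$ have positive limits. So $H(R)<0$ forces $R\to\infty$, and the asymptotics follow. ∎

Until the end of Section 4, a *model* is a map $u$ from §1.2. It is labelled by $\kappa$ if $n\ge7$ and by $t$ if $n\le6$. We write $\kappa,a,\Psi,V,\nu_\kappa$ for its data, without yet assuming that $\kappa$ determines $t$.

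By construction, $u$ is $C^1$ away from the origin and $|u|=1$ on the core. It satisfies $-\Delta u=Vu$ in $B$ and $\partial_ru=\kappa u$ on $\partial B$. Hence
$$\int_B\nabla u\cdot\nabla v\,dx=\int uv\,d\nu_\kappa\qquad\text{for all Lipschitz }v.\tag{2.1}$$

Since $f>0$, we can write $f=\rho\sin\theta$ and $h=\rho\cos\theta$ with $\rho>0$ and $0<\theta<\pi$. Put
$$s=\sin\theta,\quad c=\cos\theta,\quad p=\frac{\dot\rho}{\rho},\quad q=\frac{\dot\theta}{s},\quad w=\rho^2-1,\quad D=1-\frac{\dot f}{f}=1-p-qc.$$
For $n\ge7$ we have $c=q=0$. The equations for $f$ and $h$ give $(r^{m-1}\rho^2\dot\theta)^{\displaystyle\cdot}=mr^{m-1}\rho^2sc$ on $(0,1]$. Equivalently,
$$\dot q=-(m-1+2p)\,q+(m-q^2)\,c.\tag{2.2}$$
The boundary condition says that $p(1)=\kappa$ and $q(1)=0$.

On the core, $\big(r^{m-1}(ms^2-\dot\theta^2)\big)'=(m-1)r^m|\nabla u|^2$. Integrating,
$$\int_BV\,dx=\omega\Psi,\qquad\text{so}\qquad M:=\nu_\kappa(\overline B)=\omega(\kappa+\Psi).\tag{2.3}$$

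**Lemma 2.**

1. *On $(0,1]$ we have $w\ge0$, $p\ge0$ and $D>0$.*
2. *If $n\le6$, then $0<q<1$ on $(0,1)$. The function $h$ has exactly one zero $r_*\in(0,1)$, this zero is simple, and $h(1)<0$.*
3. *The function $w/r$ is nondecreasing on $(0,1]$.*

*Proof.* (1) On the core, $w=p=0$ and $D=1-qc>0$. On the shell, $\Delta w=2|\nabla u|^2$ and $w(a)=w'(a)=0$, so $w,w'\ge0$. There $f-\dot f$ is a positive multiple of $r^{-m}$, so $D>0$.

(2) Lemma 1 gives $q>0$ on $(0,1)$, $q<1$ on the core, and $h(1)<0$. At a point where $q=1$, (2.2) gives $\dot q=-(m-1)(1-c)-2p<0$. So $q$ never reaches $1$. The claim about $r_*$ follows from $\dot\theta>0$.

(3) We first check that $h^2\le1+f^2$ on the shell. For $n\ge7$ this is trivial, so let $n\le6$. Since $h$ is nonincreasing, $h\le1$, and only the range $r>r_*$ needs an argument. We have
$$(\dot\theta^2+mc^2)^{\displaystyle\cdot}=-2(m-1+2p)\dot\theta^2\le0,$$
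and $\dot\theta^2+mc^2=q^2<1$ at $r_*$. So $c^2<1/m\le1/2$ on $[r_*,1]$, which gives $h^2\le f^2$ there.

Now let $y=\dot w-w$. It vanishes on the core. On the shell,
$$\dot y+my=2r^2|\nabla u|^2-mw\ge2mf^2-mw=m(1+f^2-h^2)\ge0.$$
Hence $y\ge0$, which is the claim. ∎

**Lemma 3.** *Every model satisfies $\lambda_1(B,\nu_\kappa)\ge1$.*

*Proof.* For each Lipschitz $v$ we must find a constant $\gamma$ with $\int(v-\gamma)^2d\nu_\kappa\le\int_B|\nabla v|^2$. Write $v=v_0(r)+v_1$, where $v_0$ is the spherical mean. Both integrals split, so we treat $v_0-\gamma$ and $v_1$ separately.

We use Picone's inequality. If $(r^m\phi')'=r^mU\phi$, then wherever $\phi\ne0$,
$$r^m(g'^2+Ug^2)\ge(r^mg^2\phi'/\phi)'.\tag{2.4}$$

Since $v_1$ has mean zero on spheres,
$$\int_B|\nabla v_1|^2\ge\int_B\big(|\partial_rv_1|^2+mr^{-2}v_1^2\big).$$
Integrate (2.4) along each ray with $\phi=f$ and $U=mr^{-2}-V$. Since $f'/f=O(1/r)$ and $f'(1)=\kappa f(1)$, we get $\int_B|\nabla v_1|^2\ge\int v_1^2\,d\nu_\kappa$.

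If $n\le6$, take $\gamma=v_0(r_*)$ and $g=v_0-\gamma$. Integrate (2.4) on $(0,r_*)$ and on $(r_*,1)$ with $\phi=h$ and $U=-V$. The terms at $r_*$ vanish because $g(r_*)=0$ and the zero of $h$ is simple. Since $h'(1)=\kappa h(1)$, we get $\int_B|\nabla g|^2\ge\int g^2d\nu_\kappa$.

If $n\ge7$, take $\gamma=v_0(1)$, so that $g=v_0-\gamma$ vanishes on $\partial B$. The same bound follows from Hardy's inequality, because $V\le mr^{-2}\le\frac{(n-2)^2}{4}r^{-2}$. ∎

## 3. The trial maps

Extend the model to $\mathbb R^n$ by
$$\rho(r)=\rho(1)\big(1+\kappa(r-1)\big),\qquad\theta(r)=\theta(1)\qquad\text{for }r\ge1.$$
This extension is $C^1$ across $r=1$.

Let $\psi=\log\tan(\theta/2)$, so that $s=\operatorname{sech}\psi$, $c=-\tanh\psi$ and $\dot\psi=q$. For $b\in\mathbb R$ define
$$s_b=\operatorname{sech}(\psi+b),\qquad c_b=-\tanh(\psi+b),\qquad u_b=\rho\,\Big(s_b\frac xr,\ c_b\Big).$$
Thus $u_0=u$ and $|u_b|=\rho$. The direction $u_b/\rho$ is obtained from $u/\rho$ by a conformal diffeomorphism of $\mathbb S^n$.

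If $n\le6$, call $b$ *admissible* when $b\ge b_0:=-\psi(1)$. Note that $b_0<0$. If $n\ge7$, only $b=0$ is admissible.

We have $|\nabla u_b|^2=\rho'^2+E_b$, where
$$E_b=\frac{\rho^2s_b^2\,(m+q^2)}{r^2}.$$
Define
$$G_b=|\nabla u_b|^2-\kappa\operatorname{div}\Big(w\frac xr\Big)=E_b+K,\qquad K=\rho'^2-2\kappa\rho\rho'-\kappa m\frac wr .$$

**Lemma 4.** *For admissible $b$, the function $E_b$ is strictly decreasing on $(0,\infty)$. Moreover $K\ge K(1)$ on $(0,1]$ and $K\le K(1)$ on $[1,\infty)$.*

*Proof.* **The function $K$.** For $r\le1$, Lemma 2 gives
$$K=(\rho'-\kappa\rho)^2-\kappa^2\rho^2-\kappa m\frac wr\ \ge\ -\kappa^2\rho(1)^2-\kappa m\,w(1)=K(1).$$
For $r\ge1$, $\rho'$ is a nonnegative constant. Also $(rw'-w)'=rw''\ge0$, so $w/r$ remains nondecreasing. Hence $K$ is nonincreasing on $[1,\infty)$.

**The function $E_b$: the easy ranges.** For $r\ge1$ we have $q=0$, $s_b$ is constant, and $\rho/r=\rho(1)(\kappa+(1-\kappa)/r)$ is strictly decreasing. If $n\ge7$ and $r\le1$, then $E_0=mf^2/r^2$ is strictly decreasing because $D>0$.

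Now let $n\le6$ and $r<1$. Then
$$\tfrac12(\log E_b)^{\displaystyle\cdot}=p+qc_b-1+\frac{q\dot q}{m+q^2}.\tag{3.1}$$
On the core this is negative, since $p=0$, $0<q<1$ and $\dot q<0$.

**The function $E_b$ on the shell.** Substituting $p=1-D-qc$ into (2.2) gives
$$q\dot q=-(m+1-2D)q^2+(m+q^2)qc.$$
So (3.1) becomes
$$\tfrac12(\log E_b)^{\displaystyle\cdot}=-D\,\frac{m-q^2}{m+q^2}+q\Big(c_b-\frac{m+1}{m+q^2}\,q\Big).$$
Since $D>0$ and $0<q<1$, it suffices to prove $c_b\le q$. Admissibility gives
$$c_b\le\tanh\big(\psi(1)-\psi(r)\big).$$

Suppose first that $r\ge r_*$. On $[r,1]$ we have $c\le0$, so $\dot q\le-q$ by (2.2). Therefore
$$c_b\le\psi(1)-\psi(r)=\int_r^1q(\xi)\,\frac{d\xi}{\xi}\le q(r)-q(1)=q(r).$$

Suppose next that $a<r<r_*$. Then $\psi(r)<0<\psi(1)$. Subadditivity of $\tanh$ on $[0,\infty)$ and monotonicity of $\rho$ give
$$c_b\le c(r)-c(1)\le\frac{h(r)-h(1)}{\rho(r)}.$$
On the shell, $h-A_3$ is a nonnegative multiple of $r^{1-m}$. Hence
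$$h(r)-h(1)\le h(r)-A_3=-\frac{\dot h(r)}{m-1}\le-\dot h(r).$$
Finally $-\dot h/\rho=qs^2-pc\le q$, because $p\ge0$ and $c>0$. So $c_b\le q$ in this case too. ∎

**Lemma 5.** *Let $I(b)=\int_BG_b\,dx$. Then $I(0)=M$. If $n\le6$, then $I$ is strictly increasing for $b<0$ and strictly decreasing for $b>0$.*

*Proof.* The energy of $u$ on the core is $\omega\Psi$, by (2.3). On the shell it is $\kappa\omega\rho(1)^2$, by Green's formula. Hence
$$I(0)=\omega\Psi+\kappa\omega\rho(1)^2-\kappa\omega\,w(1)=M.$$

Let $n\le6$ and $Y=r^{m-1}\rho^2$. Since $K$ does not depend on $b$,
$$I'(b)=2\omega\int_0^1Ys_b^2\,c_b\,(m+q^2)\,\frac{dr}r .$$
By (2.2),
$$(Yqs_b^2)^{\displaystyle\cdot}=Ys_b^2\big((m-q^2)c+2q^2c_b\big).$$
The function $Yqs_b^2$ vanishes at $r=0$ and at $r=1$. So the right side has integral zero against $dr/r$. Subtracting it,
$$I'(b)=2\omega\int_0^1Ys_b^2\,(m-q^2)(c_b-c)\,\frac{dr}r .$$
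Here $m-q^2>0$, and $c_b-c$ has the sign of $-b$. ∎

**Lemma 6.** *Let $\nu$ be a nonzero finite measure with compact support and no atoms. There are $z\in\mathbb R^n$ and an admissible $b$ such that $\int u_b(x-z)\,d\nu(x)=0$.*

*Proof.* The integral is continuous in $(z,b)$, by dominated convergence and the absence of atoms. Choose $L$ with $\operatorname{supp}\nu\subset(-L,L)^n$. For $i\le n$, the $i$-th component is positive when $z_i=-L$ and negative when $z_i=L$. If $n\ge7$, the last component vanishes identically, and the Poincaré–Miranda theorem on $[-L,L]^n$ gives a zero.

Let $n\le6$. For $b=b_0$ we have $c_b\ge0$ everywhere, so the last component is nonnegative. As $b\to\infty$ it decreases, for each $z$, to $-\int\rho(|x-z|)\,d\nu<0$. By compactness it is negative on all of $[-L,L]^n$ for some $b=b_1$. Apply Poincaré–Miranda on $[-L,L]^n\times[b_0,b_1]$. ∎

## 4. The upper bound

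Suppose $\lambda_1(\Omega,\nu)\ge1$, and let $\bar v$ denote the $\nu$-mean of $v$. Then the quadratic form
$$\mathcal Q(v)=\int_\Omega|\nabla v|^2dx-\int(v-\bar v)^2d\nu$$
is nonnegative on Lipschitz functions. For vector-valued maps we sum over the components.

If $n\le6$, the maps $u_b$ are locally Lipschitz. If $n\ge7$, the Lipschitz maps $\min(1,r/\varepsilon)\,u$ converge to $u$ in $H^1(\Omega)$ and in $L^2(\nu)$. So in all cases $\mathcal Q\ge0$ on the span of the Lipschitz functions and the components of $u_b$.

**Proposition 7.** *Fix a model. Let $\Omega$ be any domain, and let $\nu\ge\kappa S_\Omega$ satisfy $\lambda_1(\Omega,\nu)\ge1$. After a translation, there is an admissible $b$ with $\int u_b\,d\nu=0$ and*
$$\nu(\overline\Omega)+\mathcal Q(u_b)+\int_{\Omega\triangle B}|E_b-E_b(1)|\,dx+\big(M-I(b)\big)\ \le\ M+G_b(1)\big(|\Omega|-|B|\big).\tag{4.1}$$
*Each term on the left is nonnegative, and $G_b(1)$ is bounded independently of $b$.*

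*Proof.* Translate so that $z=0$ in Lemma 6. Since $|u_b|^2=1+w$,
$$\nu(\overline\Omega)+\mathcal Q(u_b)=\int_\Omega|\nabla u_b|^2dx-\int w\,d\nu .$$
Since $w\ge0$ and $\nu\ge\kappa S_\Omega$, the divergence theorem gives
$$\int w\,d\nu\ge\kappa\int_{\partial\Omega}w\,dS\ge\kappa\int_\Omega\operatorname{div}\Big(w\frac xr\Big)dx .$$
Hence $\nu(\overline\Omega)+\mathcal Q(u_b)\le\int_\Omega G_b\,dx$.

By Lemma 4, both $E_b-E_b(1)$ and $K-K(1)$ are nonnegative in $B$ and nonpositive outside $B$. Therefore
$$\int_\Omega G_b\,dx\le I(b)+G_b(1)(|\Omega|-|B|)-\int_{\Omega\triangle B}|E_b-E_b(1)|\,dx .$$
This proves (4.1). The last assertions follow from Lemma 5 and $0<s_b\le1$. ∎

**Proof of Theorem C.** Fix a model with parameter $\kappa$. When $|\Omega|=|B|$, (4.1) gives $\nu(\overline\Omega)\le M$. The pair $(B,\nu_\kappa)$ satisfies the hypotheses and attains equality, by Lemma 3 and (2.3).

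Conversely, suppose that equality holds. Then (4.1) forces $b=0$, $|\Omega\triangle B|=0$ and $\mathcal Q(u)=0$. Since $\Omega$ is Lipschitz, $\Omega=B$. The Cauchy–Schwarz inequality for $\mathcal Q$, together with $\int u\,d\nu=0$, gives
$$\int_B\nabla u\cdot\nabla v\,dx=\int uv\,d\nu\qquad\text{for all Lipschitz }v.$$
By (2.1), $u\,\nu=u\,\nu_\kappa$ as vector measures. Since $|u|\ge1$ away from the origin and there are no atoms, $\nu=\nu_\kappa$.

It remains to show that $\kappa$ determines $t$ when $n\le6$. Suppose two models have the same $\kappa$. Apply the inequality for each model to the measure of the other. The two masses are equal, so the equality case shows that the two densities $V$ coincide. The support of $V$ determines $a$, and $V(0)=nR^2$ determines $R$. So $t=aR$ is the same for both.

Thus $t\mapsto\kappa$ is continuous and injective. By Lemma 1(4) it is a homeomorphism of $(t_0,T]$ onto $[0,1)$. ∎

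By Lemma 1(4) and the explicit formula for $n\ge7$, the function $\Psi_n$ is continuous on $[0,1]$, and
$$\Psi_n(\kappa)\asymp(1-\kappa)^{(n-2)/n}\qquad\text{as }\kappa\to1.\tag{4.2}$$

## 5. Realizing a density by holes

The next lemma is a variant of the homogenization results in [GHL, GL, GKL]. We need the regime in which the outer boundary and the holes both contribute to the limit, so we include a proof.

**Lemma 8.** *Let $0\le\beta\in C_c(B)$ and $\nu=S_B+\beta\,dx$. There are smooth domains $\Omega_\varepsilon\subset B$ such that, as $\varepsilon\to0$,*
$$|\Omega_\varepsilon|\to|B|,\qquad|\partial\Omega_\varepsilon|\to\nu(\overline B),\qquad\sigma_k(\Omega_\varepsilon)\to\lambda_k(B,\nu)\quad\text{for every }k.$$

*Proof.* Tile $\mathbb R^n$ by cubes $Z$ of side $\varepsilon$ with centers $x_Z$. Whenever $\beta(x_Z)>0$, remove from $B$ the closed ball $O_Z$ centered at $x_Z$ with $|\partial O_Z|=\beta(x_Z)\varepsilon^n$. Its radius is $r_Z=O(\varepsilon^{n/(n-1)})=o(\varepsilon)$. For small $\varepsilon$ these cubes lie in $B$, and what remains of $B$ is a smooth domain $\Omega_\varepsilon$. The first two limits are clear.

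Let $v\in H^1(B)$, and let $v_Z$ be its mean on $Z$. The scaled trace inequality on $O_Z$, Hölder's inequality and the Sobolev–Poincaré inequality on $Z$ give
$$\int_{\partial O_Z}|v-v_Z|^2\lesssim r_Z\int_{O_Z}|\nabla v|^2+r_Z\|v-v_Z\|^2_{L^{2n/(n-2)}(Z)}\lesssim r_Z\int_Z|\nabla v|^2 .$$
Also $\int_Z|v-v_Z|^2\lesssim\varepsilon^2\int_Z|\nabla v|^2$.

Put $\beta_\varepsilon=\sum\beta(x_Z)\mathbf 1_Z$. By the two estimates, the norms of $v$ in $L^2(\bigcup\partial O_Z)$ and in $L^2(\beta_\varepsilon dx)$ both differ from $(\sum\beta(x_Z)\varepsilon^nv_Z^2)^{1/2}$ by $o(1)\|\nabla v\|_{L^2(B)}$. Since $\beta_\varepsilon\to\beta$ uniformly,
$$\Big|\int_{\partial\Omega_\varepsilon}v^2\,dS-\int v^2d\nu\Big|\le o(1)\,\|v\|_{H^1(B)}^2,\tag{5.1}$$
uniformly in $v$. Testing with the first $k+1$ eigenfunctions of $(B,\nu)$ gives $\limsup\sigma_k(\Omega_\varepsilon)\le\lambda_k(B,\nu)$.

For the reverse inequality, take the first $k+1$ Steklov eigenfunctions of $\Omega_\varepsilon$, orthonormal in $L^2(\partial\Omega_\varepsilon)$. Extend them harmonically into the holes. By scaling, the energy in $O_Z$ is at most a dimensional constant times the energy in the annulus $2O_Z\setminus O_Z$. The extensions have bounded energy and bounded trace on $\partial B$, so they are bounded in $H^1(B)$.

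Pass to a subsequence along which $\sigma_k(\Omega_\varepsilon)$ tends to its lower limit $\sigma$ and the extensions converge weakly. By (5.1) and compactness of $H^1(B)\to L^2(\nu)$, the limits are orthonormal in $L^2(\nu)$. Let $v_\varepsilon$ be a linear combination of the extensions with fixed coefficients, and let $v$ be its limit. Then $\mathbf 1_{\Omega_\varepsilon}\nabla v_\varepsilon\rightharpoonup\nabla v$ in $L^2(B)$, so $\int_B|\nabla v|^2\le\sigma\int v^2d\nu$. Hence $\lambda_k(B,\nu)\le\sigma$. ∎

## 6. Proofs of Theorems A and B and Corollary D

**Proof of Theorem B.** Let $|\Omega|=|B|$ and $\kappa=\sigma_1(\Omega)$. The isoperimetric inequality gives $|\partial\Omega|\ge\omega$. By Brock's theorem, $\kappa\le1$, with equality only for balls. If $\kappa<1$, Theorem C with $\nu=\kappa S_\Omega$ gives
$$\kappa\,|\partial\Omega|<\omega\big(\kappa+\Psi_n(\kappa)\big).\tag{6.1}$$
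The inequality is strict because $V_\kappa\ne0$. This proves one inclusion.

For the other, it suffices to approximate pairs with $0<\kappa<1$ and $1<P<1+\Psi_n(\kappa)/\kappa$. By (2.3) we can choose $\beta\in C_c(B)$ with
$$0\le\beta\le V_\kappa/\kappa,\qquad\int\beta\,dx=\omega(P-1).$$
Lemma 3 and monotonicity in the measure give $\lambda_1(B,S_B+\beta\,dx)\ge\kappa$.

For $0<\delta\le1$, replace $\beta$ by $\delta^{-n}\beta(x/\delta)$. The total mass remains $\omega P$, and $\lambda_1$ is continuous in $\delta$. Moreover $\lambda_1\to0$ as $\delta\to0$. Indeed, a cutoff equal to $1$ on $\{r\le\delta\}$ and to $0$ on $\{r\ge2\delta\}$ has energy $O(\delta^{n-2})$, while its variance stays bounded below. So $\lambda_1=\kappa$ for some $\delta$. Apply Lemma 8 to that measure and rescale the domains to volume $|B|$. ∎

**Proof of Corollary D.** We may assume $\lambda_1(\Omega,\nu)>0$. Apply Theorem C with $\kappa=0$ to the measure $\lambda_1(\Omega,\nu)\,\nu$, and note that $\Psi_n(0)=\frac{n-1}{n-2}\sin^2\Theta(T)$. Sharpness for Steklov eigenvalues follows from Theorem B by letting $\kappa\to0$. ∎

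**Proof of Theorem A.** By (4.2), $W_n>1$. So balls satisfy the strict inequality. For every other domain it follows from (6.1) after scaling to $|\Omega|=|B|$.

Theorem B and its proof show that $W_n$ is optimal among smooth domains. By [FS, Theorem 1.2], when $n\ge3$ every smooth domain contains smooth subdomains with connected boundary whose volume, boundary area and $\sigma_1$ are arbitrarily close to its own. So $W_n$ is optimal in that class too.

Now let $\Omega_j$ be a maximizing sequence with $|\Omega_j|=|B|$. Pass to a subsequence with $\sigma_1(\Omega_j)\to\kappa$. By (6.1) and continuity of $\Psi_n$, this $\kappa$ realizes $W_n$. In particular $0<\kappa<1$.

Dilate $\Omega_j$ by factors tending to $1$, so that $\sigma_1(\Omega_j)=\kappa$ exactly. This does not affect the conclusions. Put $\nu_j=\kappa S_{\Omega_j}$. Then $|\Omega_j|\to|B|$ and $\nu_j(\mathbb R^n)\to M$. Let $\mathcal Q_j$ be the corresponding forms. After translations, Proposition 7 and Lemma 5 give
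$$b_j\to0,\qquad\mathcal Q_j(u_{b_j})\to0,\qquad\int_{\Omega_j\triangle B}|E_{b_j}-E_{b_j}(1)|\,dx\to0.$$

The functions $E_{b_j}$ are decreasing and converge pointwise to the strictly decreasing function $E_0$. So for each $\delta>0$ and all large $j$, the last integrand has a positive lower bound on $\{|r-1|\ge\delta\}$, independent of $j$. Hence $|\Omega_j\triangle B|\to0$.

Let $v\in C_c^\infty(\mathbb R^n\setminus\{0\})$. Then $\mathcal Q_j(v)\le\int_{\mathbb R^n}|\nabla v|^2$, so Cauchy–Schwarz gives
$$\int_{\Omega_j}\nabla u_{b_j}\cdot\nabla v\,dx-\int u_{b_j}v\,d\nu_j\to0.$$
We have $u_{b_j}\to u$ in $C^1$ on the support of $v$. By (2.1), it follows that $\int uv\,d\nu_j\to\int uv\,d\nu_\kappa$.

The masses are bounded, so this convergence extends to all $v\in C_c(\mathbb R^n\setminus\{0\})$. Test the $i$-th component with $\varphi\,u^i/|u|^2$ and sum over $i$. This gives
$$\int\varphi\,d\nu_j\to\int\varphi\,d\nu_\kappa\qquad\text{for all }\varphi\in C_c(\mathbb R^n\setminus\{0\}).$$
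The total masses also converge, so no mass escapes to the origin or to infinity. Therefore $\nu_j\rightharpoonup\nu_\kappa$. ∎

## 7. Proof of Theorem E

All implied constants in this section depend only on $n$.

**Upper bounds.** Normalize $|\Omega|=1$. Tile $\mathbb R^n$ by cubes $Z$ of side $\ell\le1$. Write $\mathrm v(Z)=|\Omega\cap Z|$, and let $3Z$ and $5Z$ denote concentric dilates. Call $Z$ *light* if $\mathrm v(Z)\le\ell^n/2$, and *heavy* otherwise.

We claim that for at least $\ell^{1-n}/2$ cubes $Z$ there is a function supported in $5Z$ with Steklov quotient $\lesssim1/\ell$.

*Case 1: the light cubes contain at least half of the volume.* Since $\sum\mathrm v(3Z)=3^n$, the cubes with $\mathrm v(3Z)>4\cdot3^n\,\mathrm v(Z)$ contain volume at most $1/4$. Hence at least $\ell^{-n}/2\ge\ell^{1-n}/2$ light cubes satisfy
$$\mathrm v(Z)>0,\qquad \mathrm v(3Z)\le4\cdot3^n\,\mathrm v(Z).$$
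For these cubes, the relative isoperimetric inequality gives
$$|\partial\Omega\cap Z|\gtrsim\mathrm v(Z)^{1-1/n}\ge\mathrm v(Z)/\ell.$$
A cutoff equal to $1$ on $Z$ and supported in $3Z$ has energy $\lesssim\mathrm v(Z)/\ell^2$ in $\Omega$. This proves the claim in Case 1.

*Case 2: the heavy cubes contain at least half of the volume.* Then there are at least $\ell^{-n}/2$ heavy cubes. By the Loomis–Whitney inequality, in some coordinate direction at least $\ell^{1-n}/2$ rows contain a heavy cube. Each such row contains a heavy cube $Z$ adjacent to a light cube $Z'$.

The set $\Omega$ fills between $1/4$ and $3/4$ of the box $Z\cup Z'$. So $|\partial\Omega\cap3Z|\gtrsim\ell^{n-1}$, again by the relative isoperimetric inequality. A cutoff equal to $1$ on $3Z$ and supported in $5Z$ has energy $\lesssim\ell^{n-2}$. This proves the claim in Case 2.

At least a fraction $5^{-n}$ of the selected cubes are congruent modulo $5\ell\mathbb Z^n$. Their cutoffs are nonzero on disjoint sets. Choosing $\ell^{1-n}=2\cdot5^n(k+1)$, we obtain
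$$\sigma_k(\Omega)\lesssim k^{1/(n-1)}.\tag{7.1}$$

We also use the inequality
$$\sigma_k(\Omega)|\partial\Omega|\lesssim|\Omega|^{(n-2)/n}k^{2/n}$$
of [CEG]. For Lipschitz domains it follows from [GNY, Remark 5.10], as recalled in [V, §1]. Together with (7.1), it gives
$$\sigma_k^{n-1}|\partial\Omega|=\big(\sigma_k|\partial\Omega|\big)\,\sigma_k^{n-2}\lesssim k^{\frac2n+\frac{n-2}{n-1}}=k^{\frac{n^2-2}{n(n-1)}}.$$

**Lower bounds.** The ball shows that (7.1) is optimal. It also handles $k=1$ in the second estimate.

Let $k\ge2$, $j=\lfloor k/2\rfloor$ and $L=k^{\frac2n-\frac1{n-1}}$. Fix a nonzero $\beta\in C_c(B)$ with $0\le\beta\le1$, and put $\nu=S_B+L\beta\,dx$.

Suppose $v$ is orthogonal in $L^2(\partial B)$ to the first $j$ Steklov eigenfunctions of $B$, and in $L^2(B)$ to the first $j$ Neumann eigenfunctions of $B$, counting constants in both lists. Weyl's laws on the ball give
$$\int v^2d\nu\lesssim\big(j^{-\frac1{n-1}}+Lj^{-\frac2n}\big)\int_B|\nabla v|^2\lesssim k^{-\frac1{n-1}}\int_B|\nabla v|^2.$$
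We imposed at most $k$ linear conditions, so $\lambda_k(B,\nu)\gtrsim k^{1/(n-1)}$. Also $\nu(\overline B)\gtrsim L$. By Lemma 8 there is a smooth domain with
$$\sigma_k^{n-1}|\partial\Omega|\gtrsim kL=k^{\frac{n^2-2}{n(n-1)}}.\qquad∎$$
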